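\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbf B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\begin{document}

\title[Generic singular sets of area minimizing currents]{Generic singular sets of area minimizing currents:\\ topological codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Almgren, the interior singular set of an $n$-dimensional area minimizing rectifiable current has dimension at most $n-2$, and complex varieties attain this bound. We show that for $n\geq3$ and a generic smooth ambient metric, the singular set of every locally area minimizing current has topological dimension at most $n-3$. There is no restriction on the codimension or the multiplicity, branch points are included, and the number $n-3$ cannot be lowered. The proof combines a linking argument, the decay estimates of Krummel--Wickramasekera and of De~Lellis--Minter--Skorobogatova, and a random perturbation of the metric at all scales.
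\end{abstract}

\maketitle

\section{Introduction}

This article asks whether the largest singular sets that an area minimizing current can have are stable under perturbation of the ambient metric. Throughout, a \emph{minimizer} is an $n$-dimensional integer multiplicity rectifiable current $T$ which has no boundary, and is locally area minimizing, in an open subset of a Riemannian manifold of dimension $n+m$. Its singular set $\sing T$ consists of the points near which $\spt T$ is not an embedded submanifold.

\subsection{The work of Almgren and its refinements}
Almgren \cite{Alm} proved that $\sing T$ has Hausdorff dimension at most $n-2$; see also \cite{DS1,DS2,DS3}. The hard case is that of branch points, where a tangent cone is a plane of higher multiplicity and the linearized object is a multi-valued Dirichlet energy minimizer. Krummel and Wickramasekera \cite{KW} showed that such a function decays to a unique cylindrical tangent function at $\cH^{n-2}$-a.e.\ branch point. For currents, it is now known that $\sing T$ is countably $(n-2)$-rectifiable and that the tangent cone is unique $\cH^{n-2}$-a.e. This is due to De~Lellis, Minter and Skorobogatova \cite{DSk,DMS} and, independently, to Krummel and Wickramasekera, who also obtain asymptotic normal forms \cite{KW3,KW4}. For arbitrary smooth metrics little more can be said about the shape of $\sing T$, since it may be a fractal \cite{Liu2}.

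\subsection{The present work}
We write $\dim$ for the topological (covering) dimension.

\medskip\noindent\textbf{Theorem A.} \emph{Let $n\geq3$, $m\geq1$, and let $M$ be a smooth manifold of dimension $n+m$. There is a residual set of smooth metrics on $M$, in the topology of local smooth convergence, for each of which every $n$-dimensional minimizer $T$, in any open subset of $M$, satisfies
\[\dim\sing T\leq n-3.\]}

Thus one residual set serves for all homology classes and all Plateau problems.

\medskip\noindent\textbf{Corollary.} \emph{For these metrics, $\sing T$ is nowhere dense in every $(n-2)$-dimensional submanifold. In particular $T$ neither branches nor crosses itself along such a submanifold. If $n=3$, then $\sing T$ is totally disconnected.}
\medskip

The bound is sharp: for $m=3$, Liu \cite{Liu1} found open sets of metrics whose minimizers have transverse self-intersections, and these are $(n-3)$-dimensional submanifolds.

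One expects Theorem~A to hold for the Hausdorff dimension as well. We do not prove this. Our argument does not exclude, for instance, a Cantor set of positive length when $n=3$.

\subsection{Other related work on generic regularity}
In codimension one, generic improvements of the dimension bound go back to Hardt--Simon \cite{HS} and Smale \cite{Sma}; see \cite{CMS} for higher dimensions. In higher codimension, White \cite{Whi} treats two-dimensional homological minimizers and smooth minimal immersions, and Carlotto--Li--Wang \cite{CLW} study persistence of isolated conical singularities.

Several of our tools have precedents. Topological obstructions were used to exclude gaps in singular sets by Simon \cite{Sim1}. Absence of gaps is the hypothesis of the local topology theorem in \cite{KW3,KW4}. Comparison of a minimizer with a smooth minimal submanifold is the theme of \cite{BD}, and separation estimates related to Lemma~\ref{blowup} appear in \cite{DMS,KW4}. Lemma~\ref{holder} is proved by the scaling method of \cite{Sim2}.

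\section{An outline of the argument}

\noindent\textbf{Step 1.} If $\dim\sing T=n-2$, then $\sing T$ is linked by small spheres. Linking passes to blow-ups and rules out gaps, so the decay theorems of \cite{KW} and \cite{DMS} apply at all scales. We arrive either at two smooth sheets crossing along an $(n-2)$-manifold, or at a set of branch points without gaps along which all blow-ups are cylindrical (Sections~\ref{sec:blowup} and~\ref{sec:link}).

\noindent\textbf{Step 2.} In the second case we split the sheets repeatedly, until each remaining cluster agrees with a minimal graph to infinite order (Section~\ref{sec:sheets}). We call the outcome of these two steps a \emph{germ}.

\noindent\textbf{Step 3.} Germs are overdetermined. If two germs are close, then their metrics cannot differ appreciably by a suitable bump placed off the axis. Moreover, germs that are close at one scale fall into boundedly many classes that are much closer at the next (Section~\ref{sec:pairs}).

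\noindent\textbf{Step 4.} We add independent random bumps to the metric at every scale. From one scale to the next, the number of possible germs grows by a bounded factor, while each survives with small probability. So almost surely there are none (Section~\ref{sec:proofs}).

\section{Preliminaries}

By Federer's bound $n-7$ for hypersurfaces we may assume $m\geq2$. All metrics are of class $C^6$ at least. We work in charts and write $X=(x,v)\in\R^n\times\R^m$ and $x=(z,y)\in\C\times\R^{n-2}$. We set $\pi(X)=x$ and $L=\{z=0\}\subset\R^n$. Balls in $\R^n$ and $\R^{n+m}$ are denoted $B_r$ and $\B_r$, the density of $T$ is $\Theta$, and the Euclidean metric is $I$. Given an integer $Q\geq 2$ we put $q=Q!$. We pass to subsequences without comment.

\subsection{Single-valued functions}
A \emph{solution} is a function whose graph is minimal and whose slope is below a small dimensional constant. Its graph is a \emph{sheet}. For metrics tending to $I$ and solutions tending to $0$, Schauder estimates and the implicit function theorem give two standard facts.
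\begin{itemize}
\item[(S1)] If $f_j$ are solutions on a ball, $h_j\to0$ and $w$ is harmonic, then on any smaller ball there are solutions $\tilde f_j$ with $(\tilde f_j-f_j)/h_j\to w$.
\item[(S2)] Solutions on the members of a fixed finite open cover of a closed ball, which differ by $O(h_j)$ on overlaps, are within $O(h_j)$ of one solution on that ball.
\end{itemize}
We also use separation of variables.
\begin{itemize}
\item[(S3)] A bounded harmonic function on the $q$-fold cover of $B_1\setminus L$ is a sum of homogeneous ones, with degrees in $q^{-1}\mathbb Z$. Near $L$, its coefficient of $e^{i\nu\theta}$, where $\theta=\arg z$, has the form $\sum_{k\ge0}c_k|z|^{|\nu|+2k}\Delta^ka(y)$ with $c_0=1$ and $a$ analytic.
\end{itemize}

\subsection{Multi-valued functions}
We use the basic theory of $Q$-valued Dirichlet minimizers \cite{Alm,DS0}: the metric $\cG$, interior H\"older and energy decay estimates, compactness, and the monotone frequency $N_w(x,r)$ with limit $\cN_w(x)$ at $r=0$.

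A \emph{cylinder} is a non-zero, average-free, homogeneous Dirichlet minimizer that is invariant along an $(n-2)$-plane, its axis. If the axis is $L$, its branches are $\re(cz^\alpha)$ with $c\in\C^m$ and degree $\alpha\in q^{-1}\mathbb N$. Distinct branches do not meet off $L$. A cylinder is \emph{normalized} if the largest distance between two values over a point of $\overline B_1$ is $1$.

For a non-zero average-free Dirichlet minimizer $w$, the set $Z_w=\{w=Q\llbracket0\rrbracket\}$ has locally finite $\cH^{n-2}$ measure \cite{DMSV}. At almost every point of it the tangent function is unique and is a cylinder \cite{KW}.

\begin{theorem}[\cite{KW}]\label{kw}
Given $\alpha$ there are $\delta_0,\mu,C>0$ as follows. Let $w$ be an average-free Dirichlet minimizer on $B_4$, uniformly within $\delta_0$ of a normalized cylinder of degree $\alpha$ with axis $L$. Suppose that $\{\cN_w\geq\alpha\}$ meets every disc $\{|z|<1\}\times\{y\}$, $|y|<2$. Then $Z_w\cap B_1$ is a Lipschitz graph over $L$. For each $x$ in it there is a cylinder $\varphi_x$ of degree $\alpha$, of size between $C^{-1}$ and $C$, with
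\[\sup_{B_\rho}\cG(w(x+\cdot),\varphi_x)\leq C\rho^{\alpha+\mu}\qquad(\rho\leq1).\]
\end{theorem}

This is the iteration in the proof of \cite[Lemma 13.1]{KW}, in the case where the gap alternative of \cite[Lemma 5.6]{KW} never occurs. The $L^2$ estimate there gives the uniform one by interpolation with the H\"older estimate. The constants are uniform because the normalized cylinders of a given degree form a compact set.

\subsection{Area minimizing currents}
If $Z$ is closed and $\cH^{n-1}$-null, the restriction of a minimizer to a union of components of $\spt T\setminus Z$ is again a minimizer.

\begin{theorem}\label{known}
Let $T$ be a minimizer.
\begin{itemize}
\item[(a)] $\sing T$ is countably $(n-2)$-rectifiable. At $\cH^{n-2}$-a.e.\ point the tangent cone is unique, and is either a multiple of a plane or a sum of planes meeting pairwise in one common $(n-2)$-plane.
\item[(b)] If the sum of two transverse oriented $2$-planes in $\R^4$ is minimizing, they are complex lines for one orthogonal complex structure.
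\item[(c)] Suppose that the tangent cone at $Y\in\sing T$ is unique and is a multiple of a plane. Then there are $N$ and $r_j\to0$ such that $\spt T\cap\B_{r_j}(Y)$ is not within $r_j^N$ of any $1$-Lipschitz graph over that plane.
\end{itemize}
\end{theorem}

Part (a) is the main result of \cite{DMS}, and (b) is due to Morgan \cite{Mor}. Part (c) is Almgren's finite order of contact \cite{DS3}, and can be read off in the notation of \cite[Section 2]{DSk}. The normal approximation has $L^2$ norm at least a power of the radius along some sequence of radii. If there is a last interval of flattening, this follows from the frequency bound. Otherwise it follows, at the stopping radii, from the separation and splitting estimates of \cite[Section 3]{DS2}. The fine blow-up along that sequence is non-zero and average-free, which gives (c).

We next recall \cite[Theorem 2.5]{DMS}. Consider unions $\mathbf S$ of at most $Q$ planes meeting pairwise in an $(n-2)$-plane $V$. Let $\mathbb E(\mathbf S,r)$ be the two-sided scale invariant squared $L^2$ distance between $T$ and $\mathbf S$ in $\B_r$. Let $\mathbf E^p$ be the least squared $L^2$ distance of $T$ to a plane in $\B_1$, and let $\mathbf A$ bound the second fundamental form of an isometric embedding of the ambient manifold. There are $\e_0,r_0,C$ with the following property. Suppose that
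\begin{itemize}
\item $\mathbf S$ is not a plane, $\|T\|(\B_1)\leq(Q+\frac12)\omega_n$ and $\mathbb E(\mathbf S,1)\leq\e_0^2\mathbf E^p$;
\item each point of $V\cap\B_{1/2}$ is within $\e_0$ of $\{\Theta\geq Q\}$;
\item $\mathbf A^2\leq\e_0^2\mathbb E(\mathbf S',1)$ for every union $\mathbf S'$.
\end{itemize}
Then some $\mathbf S'$ within distance $C\mathbb E(\mathbf S,1)^{1/2}$ of $\mathbf S$ has $\mathbb E(\mathbf S',r_0)\leq\frac14\mathbb E(\mathbf S,1)$.

\begin{corollary}\label{split}
Let $\Theta(Y)=Q$, $Z=\{\Theta\geq Q\}$, $Z\ni X_j\to Y$ and $r_j\to0$. Let $\mathbf S_j$ be unions as above, with axes $V_j$ and opening angles $b_j\gg r_j$. Assume that they converge to a non-planar such union or, after $v$ is divided by $b_j\to0$, to the graph of a cylinder. Suppose that
\begin{itemize}
\item in $\B_{4r_j}(X_j)$, the Hausdorff distance between $\spt T$ and $X_j+\mathbf S_j$ is $o(b_jr_j)$;
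\item $Z$ meets each $(m+2)$-disc of radius $r_j$ normal to $V_j$ and centred on $X_j+V_j\cap\B_{2r_j}$.
\end{itemize}
Then for large $j$, near $X_j$, the set $Z$ is a Lipschitz graph over $V_j$ and $T=T_1+T_2$ with $\|T\|=\|T_1\|+\|T_2\|$. Here $T_1,T_2$ are minimizers whose supports contain $Z$ and which have no common tangent plane along $Z$.
\end{corollary}

\begin{proof}
Iterate the theorem about any $X\in Z\cap\B_{r_j}(X_j)$. At a scale $\rho$ where the condition on $\mathbf A$ fails, pass instead to a union with excess $O(\rho^2)$. The excess decays geometrically and the successive unions stay within $o(b_j)$ of $\mathbf S_j$.

By compactness (Lemma~\ref{blowup} when $b_j\to0$), at each scale $\rho$ reached, $\spt T$ is within $o(b_j\rho)$ of $X+\mathbf S_j$ and $Z$ is within $o(\rho)$ of $X+V_j$. Since $Z$ meets every normal disc, this verifies the hypothesis on $\{\Theta\geq Q\}$, so the iteration never stops. It also shows that $Z$ is a Lipschitz graph. Finally, the points near one of the limiting planes form an open and closed subset of $\spt T\setminus Z$. This defines $T_1$.
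\end{proof}

\begin{lemma}\label{mult}
There is $\delta_*=\delta_*(n,m,Q)>0$ such that the following holds. Let $\|g-I\|_{C^2(\B_1)}\leq\delta_*$, and let $T$ minimize area in $\B_1$ with mass at most $(Q+\frac14)\omega_n$. If $\overline\B_{\delta_*}$ contains a regular point of multiplicity at least $Q$, then $\Theta\geq Q$ on $\spt T\cap\overline\B_{\delta_*}$. In particular, near a singular point of density $Q$ all regular points have multiplicity less than $Q$.
\end{lemma}

\begin{proof}
The component of the regular set through the given point is a minimizer with density at least $Q$. By monotonicity its mass is at least $(Q-\frac14)\omega_n$. The remainder has mass at most $\omega_n/2$, so it misses $\overline\B_{\delta_*}$. The last assertion follows by Allard's theorem.
\end{proof}

\section{Statements of the main results}

\begin{definition}
A \emph{transverse germ} at $Y$ is a pair of oriented minimal $n$-submanifolds $M_1,M_2$ which meet along an $(n-2)$-submanifold through $Y$, with the following property at each point of it. The tangent planes are $V\oplus E_1$ and $V\oplus E_2$, where $E_1,E_2\perp V$ are oriented $2$-planes, $E_1\cap E_2=0$, and the orthogonal projection $E_2\to E_1$ is complex linear.
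\end{definition}

\begin{definition}\label{tangential}
A \emph{tangential germ} at $Y$, of order $\alpha\in q^{-1}\mathbb N$ with $\alpha>1$, consists of the following data, in affine coordinates centred at $Y$ and orthonormal there. There is a $C^1$ map $\Psi=(\psi,\psi^v)$ of $y$ into $\C\times\R^m$ with $\Psi(0)=0$ and $D\Psi(0)=0$. There are also continuous $\R^m$-valued maps $U_1,U_2$ on the $q$-fold cover of $\{z\neq0\}$. As $(z,y)\to0$ we require:
\begin{itemize}
\item[(i)] $U_i=o(|z|)$ and $S:=U_1-U_2=\re(cz^\alpha)+o(|z|^\alpha)$, where $0\neq c\in\C^m$;
\item[(ii)] the functions $u_i$ defined by $u_i(z+\psi(y),y)=U_i(z,y)+\psi^v(y)$ are, on the ball of radius $|z|/100$ about each point, within $O(|z|^N)$ of solutions of slope $o(1)$, for every $N$.
\end{itemize}
\end{definition}

Theorem~A follows from the next two results.

\begin{theorem}\label{structure}
If $T$ is a minimizer and $\dim\sing T\geq n-2$, then the metric has a transverse or tangential germ at some point of $\sing T$.
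\end{theorem}

\begin{theorem}\label{nogerm}
Let $n\geq3$ and $K\geq6$. Let $g_0$ be a smooth metric on $\B_1$ that is uniformly close to $I$. There are $C^K$ metrics arbitrarily $C^K$-close to $g_0$, and equal to it outside $\B_{3/4}$, which have no germ of either kind in $\B_{1/2}$.
\end{theorem}

\section{Blow-ups relative to minimal graphs}\label{sec:blowup}

\begin{lemma}\label{blowup}
Let $g_j\to I$ in $C^4$. Let $T_j$ be $g_j$-area minimizing cycles over $B_1$ with bounded mass and $\pi_\#T_j=Q\llbracket B_1\rrbracket$. Suppose $\spt T_j\subset\{|v-f_j(x)|\leq h_j\}$, where $0<h_j\to0$ and $f_j\to0$ are solutions. Then the sets
\[\{(x,(v-f_j(x))/h_j):(x,v)\in\spt T_j\}\]
converge, locally in Hausdorff distance, to the graph of a $Q$-valued Dirichlet minimizer $w$. Points of density at least $Q$ accumulate only over points where all values of $w$ coincide.
\end{lemma}

We call $w$ the \emph{blow-up by $h_j$}. By (S1) we can adjust $f_j$ so that $w$ is average-free.

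\begin{proof}
Replace $v$ by $v-f_j(x)$. Then $\{v=0\}$ is minimal and $g_j\to I$ in $C^3_{\rm loc}$. Let $e$ be the orienting $n$-vector of $\R^n$ and define the form $\omega_j=\langle e,\cdot\rangle_{g_j}/|e|_{g_j}$. For unit simple $n$-vectors $\tau$,
\[|\tau|_{g_j}-\omega_j(\tau)=(1+o(1))(1-e\cdot\tau),\qquad |d\omega_j(\partial_{v^a}\wedge\tau)|\leq o(1)(|v|+|\tau-e|).\]
The second estimate expresses the minimality of $\{v=0\}$.

Let $\mathbf e(R;B)=\int_{B\times\R^m}(1-e\cdot\vec R)\,d\|R\|$ be the Euclidean excess. Let $R$ be a competitor for $T_j$ over a ball $B$. After a projection, which does not increase $\mathbf e$, it lies in $\{|v|\leq h_j\}$. Apply Stokes' theorem to $\omega_j$ and the homotopy $(x,tv)$ of $T_j-R$. This gives, uniformly in $B$,
\begin{equation}\label{almost}
\mathbf e(T_j;B)\leq(1+o(1))\,\mathbf e(R;B)+o(1)\,h_j^2|B|.
\end{equation}
Take for $R$ the image of $T_j$ under $(x,\lambda(x)v)$, where $\lambda=0$ on $B_s$ and $\lambda=1$ off $B_t$. Then
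\[\mathbf e(T_j;B_s)\leq C\mathbf e(T_j;B_t\setminus B_s)+Ch_j^2(t-s)^{-2}.\]
Hole filling gives $\mathbf e(T_j;B_s)\leq C_sh_j^2$ for $s<1$.

Put $E_j(x,r)=r^{-n}\mathbf e(T_j;B_r(x))+h_j^2$. On any sequence of balls with $E_j\to0$, \eqref{almost} says that the rescaled currents minimize Euclidean mass up to $o(E_j)$. This is all that is used in the first harmonic approximation theorem of \cite{DS1}, whose proof ends by constructing a competitor that saves a fixed fraction of the excess. Hence the currents coincide with Lipschitz $Q$-valued graphs, outside a set of measure $o(1)$ and excess $o(E_j)$. These graphs differ from Dirichlet minimizers by $o(E_j)$, both in energy and in squared $L^2$ distance.

At unit scale, this produces $w$ and shows that each point of its graph is a limit point. At smaller scales, the energy decay of Dirichlet minimizers gives $\gamma,\vartheta\in(0,1)$ such that $E_j(x,\vartheta r)\leq\vartheta^{2\gamma-2}E_j(x,r)$ whenever $j$ is large and $E_j(x,r)$ is small. Therefore, locally uniformly in $x$,
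\[E_j(x,r)\leq Ch_j^2r^{2\gamma-2}\qquad\text{for }r\geq s_j:=h_j^{1+\gamma}.\]

Suppose $(x_j,v_j)\in\spt T_j$ and $(x_j,v_j/h_j)\to(x_0,p)$, with $p$ not a value of $w(x_0)$. Choose a Lipschitz function $\zeta\geq0$ equal to $1$ near $p$ and to $0$ near those values. Let $m_j(x)$ be the slice of $T_j$ over $x$ applied to $\zeta(v/h_j)$. The Jerrard--Soner estimate \cite{DS1} gives $|Dm_j|(B_r(x_j))\leq Ch_j^{-1}r^nE_j(x_j,r)^{1/2}$.

By Poincar\'e's inequality, the means of $m_j$ over $B_r(x_j)$ and $B_{s_j}(x_j)$ therefore differ by at most $Cr^\gamma$. For small fixed $r$, the first mean tends to $0$. The second is bounded below, by the lower density bound, since $s_j=o(h_j)$ and $E_j(x_j,s_j)\to0$. This contradiction proves Hausdorff convergence.

If $w(x_0)$ has two distinct values, then $T_j$ splits over a fixed ball about $x_0$. The pieces converge to planes of multiplicity at most $Q-1$, so their densities near $x_0$ are less than $Q$.
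\end{proof}

\section{Linking and cylindrical blow-ups}\label{sec:link}

In this section and the next, $T$ is as in Theorem~\ref{structure}. Suppose the tangent cone at a singular point $Y=0$ is unique and supported on $\R^n$. Let $h(r)$ be the infimum, over solutions $f$ on $B_r$, of $\sup|v-f(x)|$ on the part of $\spt T$ near $Y$ above $B_r$. By Theorem~\ref{known}(c) there are $c>0$ and $r_j\to0$ with
\begin{equation}\label{doubling}
h(r_j)\geq c\,h(8r_j)>0.
\end{equation}
By (S1), along any such sequence the blow-up has non-zero average-free part.

\begin{lemma}\label{link}
There are a ball $\B$, an integer $Q\geq2$ and a singular point $Y\in\B$ of density $Q$, with tangent cone as in Theorem~\ref{known}(a), as follows. Put $Z=\sing T\cap\{\Theta\geq Q\}$. For some $(m+2)$-plane $P\ni Y$, some $t,c\in(0,1)$ and some $r_j\to0$, the spheres $P\cap\partial\B_{tr_j}(Y)$ have distance at least $cr_j$ from $Z$ and do not bound in $\B\setminus Z$. If the tangent cone is flat, \eqref{doubling} also holds.
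\end{lemma}

\begin{proof}
We have $\dim\sing T=n-2$. By Alexandroff's theorem on obstructions \cite{Ale}, there are a ball $\B$ and an $(m+1)$-cycle $\Sigma$ in $\B\setminus\sing T$ which does not bound there. Let $Z_Q=\sing T\cap\{\Theta\geq Q\}$. Take the largest integer $Q$ for which $\Sigma$ does not bound in $\B\setminus Z_Q$. Then $\Sigma$ bounds a polyhedral chain missing $Z_{Q+1}$.

Call $(Y,P)$ good if there are $t,c,r_j$ with all the stated properties, except possibly that of not bounding. This is a Borel condition. For each $Y$ as in Theorem~\ref{known}(a) with $\Theta(Y)=Q$, almost every $P$ is good. Indeed, suitable rescalings of $Z$ accumulate only on the axis of the cone or on a set $Z_w$, and almost every $P$ meets this set in an $\cH^1$-null set.

Apply a generic small rigid motion to the chain. By Theorem~\ref{known}(a), Fubini's theorem and the coarea inequality, it then meets $Z$ in a compact countable set. Its points $Y$ are interior to top-dimensional faces, have density exactly $Q$, and form good pairs with those faces. In particular $Q\geq2$.

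By induction on the Cantor--Bendixson rank, this set is covered by finitely many disjoint discs bounded by spheres of the above kind, as small as we wish. So $\Sigma$ is homologous in $\B\setminus Z$ to a combination of such spheres. Hence at some $Y$ infinitely many of them do not bound.
\end{proof}

Among all minimizers with $(n-2)$-dimensional singular set that are obtained by restricting $T$ to an open set, or to a summand there, choose one with $Q$ least. We call it $T$ again. A cycle that does not bound in $\B\setminus Z$ will be called \emph{linked}. By Lemma~\ref{mult}, $Z=\{\Theta\geq Q\}$ near $Y$.

\begin{lemma}\label{transverse}
If Corollary~\ref{split} applies at $Y$, there is a transverse germ.
\end{lemma}

\begin{proof}
Near $X_j$, both $T_i$ have densities less than $Q$. By the choice of $Q$, their singular sets have dimension at most $n-3$ there. So some point of the graph $Z$ is regular for both. Near it, $T$ is a sum of multiples of two submanifolds that contain $Z$ and have distinct tangent planes. The tangent cones are minimizing, so these planes meet in dimension $n-2$, and Theorem~\ref{known}(b) applies.
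\end{proof}

Suppose the tangent cone at $Y$ is not flat. Then the spheres normal to its axis are linked, so the discs they bound meet $Z$, and Lemma~\ref{transverse} proves Theorem~\ref{structure}. From now on the tangent cone at $Y$ is flat.

\begin{definition}
Let $X\in Z$. The pair $(X,r)$ is \emph{$\delta$-cylindrical of degree $\alpha$} if the following holds in some affine coordinates centred at $X$ and orthonormal there. There are a solution $f$ on $B_{5r}$ with $Df(0)=0$, a number $b>0$ and a normalized cylinder $\varphi$ of degree $\alpha$ such that
\begin{itemize}
\item $\{(x/r,(v-f(x))/br):(x,v)\in\spt T,\ |x|,|v|<5r\}$ is within Hausdorff distance $\delta$ of the graph of $\varphi$ over $B_5$;
\item the $(m+1)$-sphere of radius $r$ about $X$ normal to the axis of $\varphi$ is linked.
\end{itemize}
We put $k=r+\sup|Df|$ and call $b+k$ the \emph{size} of the pair. The degree $\alpha$ \emph{occurs at} $X_\infty$ if there is a sequence of such pairs with $X\to X_\infty$, and with $\delta$ and the size tending to $0$.
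\end{definition}

\begin{lemma}\label{occurs}
Suppose that the rescalings of $T$ by $r_j\to0$ about $X_j\to X_\infty$ have a non-zero average-free $Q$-valued blow-up $w$. Let $\Sigma$ be a cycle which stays a fixed distance from the rescalings of $Z$ and is linked for each $j$. Suppose that $\Sigma$ bounds a chain, above the domain of $w$, that misses $\{\cN_w\geq\beta\}\times\{0\}$, where $\beta\leq\infty$. Then some degree less than $\beta$ occurs at $X_\infty$.
\end{lemma}

\begin{proof}
After a small perturbation, the chain meets $Z_w\times\{0\}$ in finitely many interior points. At each of them, $w$ has a unique cylindrical tangent function, of degree less than $\beta$, whose axis is transverse to the chain. So $\Sigma$ is homologous, off $Z_w\times\{0\}$, to a combination of small spheres normal to these axes.

The rescalings of $Z$ accumulate only on $Z_w\times\{0\}$. Hence one of these spheres is linked for infinitely many $j$. The same is then true of each smaller concentric sphere once $j$ is large, and the disc it bounds contains a point of $Z$. Now take a diagonal sequence.
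\end{proof}

By Lemmas~\ref{link} and~\ref{occurs}, some degree occurs at $Y$. \emph{Let $\alpha$ be the least one.} The set of points at which a given degree occurs is closed, and the degrees are discrete. So no smaller degree occurs near $Y$.

\begin{lemma}\label{step}
There are $\delta_1,\mu,C>0$, and for each small $\vartheta>0$ an $\e>0$, as follows. Let $(X,r)$ be $\delta_1$-cylindrical of degree $\alpha$, with $X$ near $Y$ and size at most $\e$. Then for each $X'\in Z\cap\B_{r/2}(X)$, the pair $(X',\vartheta r)$ is $C\vartheta^\mu$-cylindrical of degree $\alpha$, with
\begin{equation}\label{bk}
C^{-1}\vartheta^{\alpha-1}b\leq b'\leq C\vartheta^{\alpha-1}b,\qquad k'\leq C\vartheta(k+b).
\end{equation}
\end{lemma}

\begin{proof}
Take a sequence with sizes tending to $0$, and let $w$ be the average-free blow-up. If $\delta_1$ is small, compactness shows that $w$ is within $\delta_0$ of a normalized cylinder of degree $\alpha$. The translates of the linked sphere along the axis are linked. By Lemma~\ref{occurs} and the minimality of $\alpha$, the set $\{\cN_w\geq\alpha\}$ meets every normal disc.

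So Theorem~\ref{kw} applies at the limit of $X'$, which lies in $Z_w$. Small spheres about the graph $Z_w$ are homologous to the original sphere, so they are linked. The new solution is given by (S1) and a rotation. The bound on $k'$ is the interior estimate for its second derivatives.
\end{proof}

We iterate this lemma, starting from a sequence that exhibits $\alpha$ at $Y$.

\emph{The case $\alpha<1$.} Keep the centre fixed. By \eqref{bk}, $b$ at least doubles at each step, and $k$ is at most its initial value plus $b$. So we can continue until $b$ reaches a small fixed number. Since $\Theta(X)\geq Q=\Theta(Y)$ and $X\to Y$, the rescalings of $T$ at this last scale converge to a cone. The largest diameter of a fibre of that cone over $B_t$ is linear in $t$. But it equals $b\,t^\alpha$, up to an error that is small relative to $b$ when $\vartheta$ is small. So this case is impossible.

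\emph{The case $\alpha=1$.} Keep the centre fixed. While $k>\vartheta^{1/2}b$, \eqref{bk} shows that both $k$ and $k/b$ are at least halved at each step. The size stays below $C\vartheta^{-1/2}$ times its initial value. So we reach a pair with $k\leq\vartheta^{1/2}b$. Let $\vartheta\to0$ slowly along the sequence. Then Corollary~\ref{split} applies, with $\mathbf S_j$ the graph of $b\varphi$, and there is a transverse germ.

\emph{The case $\alpha>1$.} Now the sizes decay geometrically, and the iteration continues forever at all points of $Z$ in some ball $\B'$ centred on $Z$. We obtain the following.
\begin{itemize}
\item[($\ast$)] At each point of $Z\cap\B'$, the size at scale $\rho$ is at most $C\rho^\mu$ (after decreasing $\mu$). So $T$ has tangent planes there, which vary H\"older continuously. For any $Y_j\in Z\cap\B'$ and $r_j\to0$, the rescalings of $T$ have a blow-up on $\R^n$ which is a cylinder of degree $\alpha$. The rescalings of $Z$ converge to its whole axis.
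\end{itemize}
For the statement on blow-ups, apply Theorem~\ref{kw} at a scale comparable to $\Lambda r_j$ and let $\Lambda\to\infty$. For the last statement, note that every small sphere about the axis is linked.

\section{Separation of the sheets}\label{sec:sheets}

We deduce from ($\ast$) that there is a tangential germ.

\subsection{A frequency gap on coverings}
Put $\gamma=1/(2q)$. Consider average-free multi-valued local Dirichlet minimizers $w$ on a finite, possibly disconnected, cover of $B_R\setminus L$, with $Q$ values in all above each point. Write $|w|(x)$ for the norm of all the values above $x$. Let $\cD$ be the class of such $w$ with $|w|\leq C|z|^\gamma$ locally.

For $w\in\cD$, the energy in $\{|z|<\rho\}$ is locally $O(\rho^{2\gamma})$. Radial vector fields centred on $L$ are tangent to $L$. So cutting off near $L$ justifies the usual variational identities, and the frequency is monotone at points of $L$. Taking tangent functions repeatedly at points of $L$, we reach a cylinder in $\cD$. Its degree lies in $q^{-1}\mathbb N$ and is at most the initial frequency.

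\begin{lemma}\label{gap}
For $\beta\in q^{-1}\mathbb N$ there are $\eta,c>0$ as follows. If $w\in\cD$ has $\cN_w\geq\beta$ on $L\cap B_2$ and $N_w(0,2)\leq\beta+\eta$, then
\[\sup_{B_\rho}|w|\geq c\rho^\beta\sup_{B_1}|w|\qquad(\rho\leq1).\]
\end{lemma}

\begin{proof}
Take normalized $w_j$ with $\eta_j\to0$. They converge to a cylinder $\varphi$ of degree $\beta$. Fix $\e$ small compared with the separation of its distinct branches. It suffices to show that, for large $j$, $\cG(w_j,\varphi)<\e|z|^\beta$ in $B_1\cap\{|z|>|y|^2\}$.

If not, let $(z_j,y_j)$ maximize $|z|-|y|^2$ among the points where this fails. Call the maximum $t_j$. Then $\rho_j=|z_j|\to0$ and $y_j\to0$. In the region $\rho=|z|\geq P(y):=t_j+|y|^2$, match each value of $w_j$ to the nearest branch of $\varphi$. The sum of the values matched to a given branch is harmonic. Hence
\[a(\rho,y)=\oint\langle w_j,\varphi\rangle\,d\theta\Big/\oint|\varphi|^2\,d\theta\]
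is bounded and solves $\mathcal La=0$, where $\mathcal L=\partial_\rho^2+(2\beta+1)\rho^{-1}\partial_\rho+\Delta_y$.

Fix $0<\sigma<\min(1,2\beta)$ and put $\widetilde P=P+\rho^2$. Then
\[\mathcal L(\widetilde P/\rho)^\sigma\leq\widetilde P^\sigma\rho^{-\sigma-2}\big(C\rho^2/\widetilde P-\sigma(2\beta-\sigma)\big)\leq C\rho^{\sigma-2}.\]
So $(\widetilde P/\rho)^\sigma+C(\tau^\sigma-\rho^\sigma)$ is a supersolution on $\{P\leq\rho\leq\tau\}$, and it is at least $1$ where $\rho=P$. Also $a\to1$ on $\{\rho=\tau\}$. Using the maximum principle and letting $\tau\to0$, we get
\[\limsup_j|a(\Lambda\rho_j,y_j)-1|\leq C\Lambda^{-\sigma}\qquad(\Lambda\geq1).\]

The functions $\rho_j^{-\beta}w_j((0,y_j)+\rho_j\,\cdot)$ converge to a cylinder $\varphi'$ of degree $\beta$, since their frequencies at all points of $L$ and all radii tend to $\beta$. Monotonicity gives $\|\varphi'\|\leq\|\varphi\|$, and the last estimate gives $\langle\varphi',\varphi\rangle=\|\varphi\|^2$. Hence $\varphi'=\varphi$, contrary to the choice of $(z_j,y_j)$.
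\end{proof}

\subsection{Clusters}
Let $X\in\spt T\setminus Z$ and $d=d(X)=\dist(X,Z)$. Define $W_p(X)$ as the infimum of those $H$ for which $\spt T\cap\B_{d/4}(X)$ can be partitioned into at most $p$ relatively closed sets, each within $H$ of a sheet without boundary in $\B_{d/3}(X)$. Let $W_p(Y',r)$ be the supremum of $W_p$ on $\B_r(Y')$.

Below, a \emph{sequence} consists of radii $r_j\to0$ and points $Y_j\in Z$ converging in $\B'$. We rescale and rotate so that $T\to Q\llbracket\R^n\rrbracket$ and $Z\to L$. To \emph{shrink} $\B'$ is to replace it by a smaller ball centred on $Z$, not necessarily concentric.

\begin{lemma}\label{clusters}
After shrinking $\B'$, there is $p\geq1$ such that near each $X$, at scale $d(X)$, $\spt T$ consists of exactly $p+1$ clusters. They are at mutual distance at least $d^C$, and each is within $C_Nd^N$ of a sheet, for every $N$.
\end{lemma}

\begin{proof}
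Consider the following statement.
\begin{itemize}
\item[($H_p$)] There is $\beta_p$ such that along every sequence, locally off $L$, the current splits into at most $p$ groups at mutual distance $\gg W_p(Y_j,r_j)>0$. Their average-free blow-ups by $W_p(Y_j,r_j)$ form a cylinder in $\cD$ of degree $\beta_p$, with more than $p$ distinct branches in all. Moreover $W_p(Y',r)\geq r^C$ for small $r$.
\end{itemize}
By ($\ast$), ($H_1$) holds, while ($H_Q$) is impossible. Assume ($H_p$) and put $W=W_{p+1}$. We show that, after shrinking, either the lemma or ($H_{p+1}$) holds.

\emph{Limits of $W$.} Take a sequence and $H_j>0$ with $W(Y_j,tr_j)=O(H_j)$ for each $t<R$. We claim that there is an average-free local minimizer $w$, on a cover of $B_R\setminus L$, such that whenever $X_j\to x\notin L$ with $2|x|<R$,
\begin{equation}\label{govern}
C^{-1}|w|(x)\leq\liminf\frac{W(X_j)}{H_j},\qquad\limsup\frac{W(X_j)}{H_j}\leq C\sup_{B_{|z|/2}(x)}|w|.
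\end{equation}
Here $C$ is independent of the sequence. We call $w$ a \emph{limit of $W$}. By Lemma~\ref{blowup}, each branch of the cylinder in ($H_p$) corresponds to a cluster of $\spt T$, which lies within $o(W_p)$ of a sheet. There are two cases.

(a) There are more than $p+1$ branches. Two branches in one group differ by $\re(cz^{\beta_p})$, whose supremum on a ball of radius comparable to $|z|$ is comparable to $|c||z|^{\beta_p}$. So $W/W_p(Y_j,r_j)$ is asymptotically comparable to a positive multiple of $|z|^{\beta_p}$. We take for $w$ a multiple of the cylinder.

(b) There are exactly $p+1$ branches. Then nearly optimal partitions for $W$ consist of the clusters. We take for $w$ their average-free blow-ups by $H_j$. The upper bound in \eqref{govern} follows from (S2) and (S1).

\emph{Decay at the axis.} For small $r$ and $X\in\B_r(Y')$ we have
\begin{equation}\label{decay}
W(X)\leq C(d(X)/r)^\gamma\,W(Y',2r).
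\end{equation}
If not, nearly maximize $W(X)\big(\dist(X,\partial\B_{2r}(Y'))/d(X)\big)^\gamma$, which is bounded because $W\leq d$. Rescale by $d(X)$ about the nearest point of $Z$, and take $H=W(X)$. The limit $w\neq0$ satisfies $|w|\leq C|z|^\gamma$ on all of $\R^n$. So it has constant frequency $\gamma$ at each point of $L$ and is a cylinder of degree $\gamma$, which is impossible.

By \eqref{decay}, all limits of $W$ belong to $\cD$. Also, for $t<R/4$, the ratio $W(Y_j,tr_j)/H_j$ lies asymptotically between $C^{-1}\sup_{B_t}|w|$ and $C\sup_{B_{2t}}|w|$.

\emph{The alternative.} Suppose first that all limits of $W$ vanish. Then $W(Y',r)=o(W(Y',8r))$ locally uniformly, so $W\leq C_Nd^N$ for all $N$. As $W_p(Y',r)\geq r^C$, case (a) never arises, and the lemma holds.

Otherwise, tangent functions of limits are limits, by a diagonal argument. So some limits are cylinders; let $\beta$ be their least degree. Every non-zero limit has $\cN_w\geq\beta$ on $L$. Let $\eta$ be as in Lemma~\ref{gap}. For large fixed $\Lambda$ and small $r$,
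\begin{equation}\label{barrier}
0<W(Y',\Lambda r)\leq\Lambda^{\beta+\eta/2}W(Y',r)\ \Longrightarrow\ W(Y',r)\leq\Lambda^{\beta+\eta/2}W(Y',r/\Lambda).
\end{equation}
Indeed, take a limit with $H=W(Y',r)$. The hypothesis and monotonicity give $N_w(0,8)\leq\beta+\eta$. Lemma~\ref{gap} then gives $\sup_{B_{1/\Lambda}}|w|\geq c\Lambda^{-\beta}$.

By the definition of $\beta$, the hypothesis of \eqref{barrier} holds, for some arbitrarily small $r$, at all $Y'\in Z$ in some ball. Shrink $\B'$ to that ball and iterate. Then $W(Y',r)\geq r^C$ for small $r$. Every limit with $H_j=W(Y_j,r_j)$ is non-zero, is defined on $\R^n$, and has frequency at most $\beta+\eta/2$.

Lemma~\ref{gap}, applied at large radii, shows that such a limit grows at most like $|x|^\beta$. So it is a cylinder of degree $\beta$. In case (a) we keep the same groups. In case (b) we take the $p+1$ clusters as groups; since $w\neq0$ is average-free, it has more than $p+1$ branches. This proves ($H_{p+1}$).
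\end{proof}

\subsection{Regularity of the axis}
The clusters form a covering of degree $p+1\leq Q$ off $Z$. Fix $Y_0\in Z\cap\B'$ and take orthonormal coordinates at $Y_0$ in which its tangent plane is $\R^n$. Patch the approximating sheets to obtain continuous branches $u_1,\dots,u_{p+1}$ off $\Gamma=\pi(Z)$.

Let $s$ be the array of differences $u_i-u_k$. By ($\ast$), the slopes of the sheets over $B_R$ are $O(R^\mu)$. So, up to errors $O(d^N)$, $s$ locally solves a linear elliptic system which is, at every scale, within $O(R^\mu)$ of the Laplace system.

For $x_1\in\Gamma$ let $a(x_1,r)=\sup_{B_r(x_1)}|s|$ and
\[E(x_1,r)=\inf\Big(r^{-1}\sup_{\Gamma\cap B_r(x_1)}|z|+a(x_1,r)^{-1}\sup_{B_r(x_1)\cap\{|z|\geq r/10\}}|s-\re(cz^\alpha)|\Big).\]
The infimum is over $c$ and over $(n-2)$-planes through $x_1$, with normal coordinate $z$. Let $G(R)$ be the supremum of $E$ over all such balls inside $B_R$. By ($\ast$), $G(R)\to0$ as $R\to0$, uniformly in $Y_0$.

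\begin{lemma}\label{axis}
There are $\vartheta,C$, independent of $Y_0$, with $G(\vartheta R)\leq\frac12G(R)+CR^\mu$.
\end{lemma}

\begin{proof}
Consider a sequence with $R^\mu=o(G)$, where $G=G(R)$, and balls $B_r(x_1)\subset B_R$. It suffices to show that $E(x_1,2\vartheta r)\leq G/2$ eventually. Rescale the ball to $B_1$, with $a=1$, and let $\varphi=\re(cz^\alpha)$ be the optimal function there.

The set $\Gamma$ is nearly dense in the approximating planes. So the optimal planes and coefficients of overlapping balls of comparable size differ by $O(G)$. Those of a ball of radius $t$ therefore differ from those of $B_1$ by $O(G\log(2/t))$.

It follows that $(s-\varphi)/G$ converges off $L$ to a harmonic function $\xi$. Moreover, if $(z_j,y_j)\in\Gamma$, $y_j\to y$ and $z_j/G\to\eta(y)$, then
\[|\xi(z,y)+\eta(y)\cdot\nabla\varphi(z)|\leq C|z|^\alpha\log(2/|z|).\]
Here $\eta$ is bounded and $\eta(0)=0$. By (S3), $\eta(y)$ is uniquely determined and analytic, and
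\[\xi=-(D\eta(0)y)\cdot\nabla\varphi+\re(c'z^\alpha)+O(|x|^{\alpha+1/q}).\]
The first two terms are removed by tilting the plane and changing $c$. Hence $E(x_1,2\vartheta r)\leq C\vartheta^{1/q}G$ eventually.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{structure}]
By Lemma~\ref{axis}, $G(R)\leq CR^\sigma$ for some $\sigma>0$, uniformly in $Y_0$. So the optimal planes and coefficients converge, at a power rate, to H\"older continuous functions on $Z$. Thus $Z$ lies in a $C^1$ submanifold of dimension $n-2$. It is relatively open there, because all its blow-ups, with moving centres, are whole planes. Write it as the graph of $\Psi$. Pass to the $q$-fold cover, and choose two branches whose difference has non-zero coefficient at $Y_0$. These form a tangential germ.
\end{proof}

\section{Estimates for pairs of germs}\label{sec:pairs}

Let $\delta,\e>0$ be small. A \emph{configuration} is a metric $g$ on $\B_4$ with $\|g-I\|_{C^4}\leq\delta$, together with data of one of the following two \emph{types}.

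\emph{Tangential type $(\alpha,q)$.} The data are $\Psi,U_1,U_2,c$ as in Definition~\ref{tangential}, defined for $|z|,|y|\leq2$. In place of the conditions at $0$ we require
\[|\Psi(0)|\leq\tfrac1{100},\quad|D\Psi|\leq\delta,\quad|U_i|\leq\delta|z|,\quad|S-\re(cz^\alpha)|\leq\delta|c||z|^\alpha.\]
In (ii), the slopes are at most $\delta$ and the errors are at most $\delta\e|c||z|^\alpha$. Dots denote differences between two configurations. Their \emph{distance} is
\[\sup_{\B_3}|\dot g|+\sup_{|z|,|y|\leq1}\big(|\dot\Psi|+|\dot U_1|+|\dot U_2|+|\dot S|/|c|\big).\]
When this is small, the two values of $|c|$ are comparable, and either may be used.

\emph{Transverse type $\ell$.} The data are a pair $M_1,M_2$ with the properties of a transverse germ. They are graphs of slope at most $\delta$ over planes $P_1,P_2$, which meet at angles at least $1/\ell$ along an $(n-2)$-plane passing within $1/100$ of $0$. The distance is $\sup_{\B_3}|\dot g|$ plus the Hausdorff distances in $\B_2$ between corresponding, like-oriented, sheets.

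Constants may depend on the type and on a given number $\Lambda$. We call two configurations \emph{$\e$-close} if their distance is at most $\e$ and $\|\dot g\|_{C^4(\B_3)}\leq\Lambda\e$.

\begin{lemma}\label{holder}
Let $\sigma=1/(2q)$. If $\delta,\e$ are small, then $\e$-close tangential configurations satisfy, for $|z|,|y|,|y'|\leq\frac34$,
\[|\dot\Psi(y)-\dot\Psi(y')|\leq C\e|y-y'|^\sigma,\qquad|\dot U_i|\leq C\e|z|^\sigma,\qquad|\dot S|\leq C\e|c||z|^{\alpha-1+\sigma}.\]
\end{lemma}

\begin{proof}
For $r\leq1-|y|$ put
\[e(y,r)=\sup_{|y'-y|\leq r,\ r/2\leq|z|\leq r}\Big(\frac{|\dot\Psi(y')-\dot\Psi(y)|+|\dot U_1|+|\dot U_2|}r+\frac{|\dot S|}{|c|r^\alpha}\Big),\]
where $\dot U_i$ and $\dot S$ are evaluated at $(z,y')$. Then $e\leq C(\delta+\e)$. We must bound $(1-|y|)^\alpha r^{1-\sigma}e(y,r)/\e$.

Suppose its supremum tends to infinity along a sequence with $\delta,\e\to0$, and choose nearly maximal $(y,r)$. Then $r/(1-|y|)\to0$, and $e_*=e(y,r)$ satisfies $\e\ll e_*\ll1$. Also $e(y',tr)\leq Ct^{\sigma-1}e_*$ eventually, for $t$ and $|y'-y|/r$ in any bounded range.

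Translate the second configuration by $-\dot\Psi(y)$, which changes its metric by $O(\e)$ in $C^3$. Rescale by $r$ about the common point of the two axes. Let $u_i,\tilde u_i$ be the resulting functions, and let $s=u_1-u_2$ and $\tilde s=\tilde u_1-\tilde u_2$. With $a=|c|r^{\alpha-1}$, we have $s/a\to\varphi=\re(c_\infty z^\alpha)\neq0$. The quotients
\[(\tilde u_i-u_i)/e_*,\qquad(\tilde s-s)/(ae_*),\qquad(\dot\Psi(y+r\,\cdot)-\dot\Psi(y))/(re_*)\]
are locally bounded, the first two off $L$, and the third is equicontinuous. Call their limits $w_i$, $\xi$ and $(\eta,\eta^v)$.

We check that $w_i$ and $\xi$ are harmonic, with locally uniform convergence. The errors in (ii) are $o(ae_*)$, so we may work locally with exact solutions. Then $\tilde u_i-u_i$ solves a linear system close to the Laplace system, with right-hand side $O(\e)$.

Likewise, $s$ solves a linear system in divergence form. Its coefficients are averages of second derivatives of the area integrand along the segment from $u_2$ to $u_1$. The third derivatives of the integrand are $O(\delta)$, since they vanish for the Euclidean metric at slope $0$. So the coefficients for $s$ and $\tilde s$ differ by $O(\delta e_*+\e)=o(e_*)$. This gives the claim.

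The bounds on $e(y',tr)$ yield
\[|\eta|+|\eta^v|\leq C|y|^\sigma,\qquad|w_i-\eta^v|\leq C|z|^\sigma,\qquad|\xi+\eta\cdot\nabla\varphi|\leq C|z|^{\alpha-1+\sigma}.\]
Hence $|w_i|\leq C|x|^\sigma$ and $|\xi|\leq C|x|^{\alpha-1+\sigma}$ everywhere. Neither exponent lies in $q^{-1}\mathbb Z$, so (S3) gives $w_i=\xi=0$. Then $\eta=\eta^v=0$. Thus $e(y,r)=o(e_*)$, a contradiction.
\end{proof}

\begin{corollary}\label{cover}
For each $\kappa>0$ there is $N_0$, independent of all sufficiently small $\delta$ and $\e$, as follows. Any family of pairwise $\e$-close configurations is a union of $N_0$ subfamilies, in each of which the distances, measured in $\B_{1/2}$, are at most $\kappa\e$.
\end{corollary}

\begin{proof}
Consider the differences from a fixed member, divided by $\e$. By Lemma~\ref{holder} and interior estimates, they are within $C\delta$ of a fixed bounded equicontinuous family. For the transverse type, interior estimates suffice. Now apply the Arzel\`a--Ascoli theorem.
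\end{proof}

The next lemma is the point at which $n\geq3$ is essential.

\begin{lemma}\label{moment}
Let $0<\nu\in q^{-1}\mathbb Z$. Let $F$ be supported in a closed ball inside the half-ball $\{\rho>0,\ \rho^2+|y|^2<R^2\}$. Suppose that on this half-ball
\[W_{\rho\rho}+\rho^{-1}W_\rho-\nu^2\rho^{-2}W+\Delta_yW=F,\qquad W=o(\rho^\nu)\text{ as }\rho\to0.\]
Then $\int F\rho^{\nu+1}\,d\rho\,dy=0$.
\end{lemma}

\begin{proof}
By (S3), applied to $We^{i\nu\theta}$, $W$ vanishes near $\{\rho=0\}$. The half-ball has dimension $n-1\geq2$, so the complement of the closed ball in it is connected. By analyticity, $W$ has compact support. Multiply the equation by $\rho^{\nu+1}$ and integrate by parts.
\end{proof}

Fix a smooth function $\chi\geq0$ whose positivity set is $\B_{1/200}$, and a very fine lattice $\mathbb L\subset\R^{n+m}$. Let $\mathcal P$ be the space of symmetric matrices whose entries are polynomials of degree at most $3$, with a Euclidean norm. A \emph{bump} is a tensor $(\chi H)(\cdot-X_0)$, with $X_0\in\mathbb L$ and $H$ a unit vector of $\mathcal P$. The next lemma also holds, with the same proof, if the bumps are transformed by a fixed $2$-bi-Lipschitz linear map.

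\begin{lemma}\label{bump}
For each $\tau>0$ the following holds if $\delta,\e$ are small. For any family of pairwise $\e$-close configurations there is a bump $h$, supported in $\B_{1/2}\setminus\B_{1/10}$, such that any two members with $\|\dot g-t\e h\|_{C^4(\B_3)}\leq\delta\e$ have $|t|\leq\tau$.
\end{lemma}

\begin{proof}
We specify $h$ in terms of one member of the family. We then let $\delta,\e\to0$ along a sequence. The numbers $t$ are bounded, and we must show that their limit, again called $t$, is $0$. We measure $z$ from the limiting axis.

\emph{Tangential type.} Since $m\geq2$, there is a real symmetric $m\times m$ matrix $H$ with $Hc\notin\C c$. By compactness this holds quantitatively, uniformly in $c/|c|$. Let $h$ be a multiple of $\chi H_{ab}\,dv^adv^b$, centred next to a point of $\R^n$ with $|z|=\frac14$ and $y=0$. We absorb the multiple into $H$.

Let $\xi$ be the limit of $\dot s/(\e|c|)$, where $s=u_1-u_2$. Linearizing as in Lemma~\ref{holder}, and using its conclusion, we find
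\[\Delta\xi=-tH\operatorname{div}(\chi\nabla\varphi),\qquad|\xi+\eta(y)\cdot\nabla\varphi|\leq C|z|^{\nu+\sigma}.\]
Here $\nu=\alpha-1$, and $\varphi=\re(cz^\alpha)$ with $c$ now normalized. Choose a complex linear functional $\lambda$ with $\lambda(c)=0$ and $\lambda(Hc)\neq0$. Put $W=\oint\lambda(\xi)e^{-i\nu\theta}\,d\theta$.

Since $\eta\cdot\nabla\varphi=\re(\alpha\eta cz^\nu)$, we have $W=o(\rho^\nu)$. Lemma~\ref{moment} and an integration by parts on the $q$-fold cover give
\[0=\int\lambda(\Delta\xi)\,\bar z^\nu=t\,q\alpha\nu\,\lambda(Hc)\int_{\R^n}\chi\,|z|^{2\nu-2}z.\]
The last integral is non-zero, because $\chi\geq0$ is supported in a narrow sector. So $t=0$.

\emph{Transverse type.} Let $l_i$ be an affine function vanishing on $P_i$ but not on the other plane, chosen with quantitative bounds depending on $\ell$. Let $h$ be a multiple of $\chi\,l_1^2l_2\,I$, centred next to a point of $P_2$ at distance $\frac14$ from the axis. The normal displacements of the sheets, divided by $\e$, converge to fields $w_i$ on $P_i$. They satisfy
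\[\Delta w_1=0,\qquad\Delta w_2=c_1t\,\chi\,l_1^2\nabla l_2,\qquad c_1\neq0.\]

The two intersection manifolds are within $O(\e)$ of each other, and the curvatures of the sheets tend to $0$. We may therefore linearize the condition that the projection $E_2\to E_1$ is complex linear. Along the axis, the bilinear form
\[(\xi_1,\xi_2)\mapsto\langle Dw_1\,\xi_1,\xi_2\rangle+\langle\xi_1,Dw_2\,\xi_2\rangle\qquad\text{on }E_1\times E_2\]
has zero antilinear part. (Tilting $V$ contributes only at second order, and rotating the frames of $E_i$ preserves complex linearity.) Write this condition as $A_1(D_zw_1)+A_2(D_zw_2)=0$.

Using polar coordinates in each $E_i$, put
\[W(\rho,y)=\sum_{i=1}^2A_i\Big(\oint w_i\otimes(\cos\theta,\sin\theta)\,d\theta\Big).\]
Then $W=o(\rho)$, and Lemma~\ref{moment} with $\nu=1$ gives
\[t\,A_2(\nabla l_2\otimes b)=0,\qquad\text{where }b=\int_{P_2}\chi\,l_1^2\,z\neq0.\]
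Now $A_2(\nabla l_2\otimes b)$ is the antilinear part of $\langle\xi_1,\nabla l_2\rangle\langle b,\xi_2\rangle$. This form has rank one, so it is not complex linear. Hence $t=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{nogerm}]
Let $\rho_j=100^{-j}$ and $\e_j=\rho_j^{K+1}$. Choose $\omega=(H_{j,X})$ independently and uniformly in the unit ball of $\mathcal P$, and set
\[g_\omega=g_0+\sum_{j\geq j_0}\ \sum_{X\in\rho_j\mathbb L\cap\B_{2/3}}\e_j\,(\chi H_{j,X})\Big(\frac{\cdot-X}{\rho_j}\Big).\]
The series converges in $C^K$, with norm $O(\rho_{j_0})$. We show that almost surely $g_\omega$ has no germ in $\B_{1/2}$.

First rescale $g_\omega-g_{\omega'}$ by $\rho_j$. The terms of level at most $j$ sum to $O(\e_j)$ in the $C^{K+2}$ seminorm, and the others sum to $O(\e_j)$ in $C^4$. By interpolation, a $C^0$ bound $\e_j$ on $\B_3$ implies a $C^4$ bound $\Lambda\e_j$, with $\Lambda$ fixed.

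Fix a type, a small $\delta$, a rational linear frame and a large $j_1$. Let $\mathcal X$ be the set of pairs consisting of an $\omega$ and a germ of $g_\omega$ with the following property. For every $j\geq j_1$, the rescaling by $\rho_j$ about the nearest point of $\rho_j\mathbb L$ is, in that frame, a configuration of that type with parameters $\delta,\e_j$.

Whatever value of $\delta$ is assigned to each type, every germ belongs to one of these countably many sets. Indeed, we take a frame close enough to the one adapted to the germ and write the sheets as graphs in it; the errors in Definition~\ref{tangential}(ii) vanish to infinite order. So it suffices to treat one $\mathcal X$.

A \emph{cell of level $j$} is a subset of $\mathcal X$ whose members have the same lattice point at level $j$ and whose level $j$ configurations are pairwise $\e_j$-close. By separability, countably many cells of level $j_1$ cover $\mathcal X$. There are boundedly many choices for the next lattice point, and $\e_{j+1}/\e_j$ is constant. So by Corollary~\ref{cover}, each cell of level $j$ is a union of at most $N_1$ cells of level $j+1$. The number $N_1$ does not depend on $\delta$ or $j_1$.

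Fix a nested chain of cells of levels $j_1,\dots,J$. Let $\Omega$ be the closure, in the product topology, of the set of $\omega$ appearing in the last cell. For each level $j$, Lemma~\ref{bump} gives a bump $h_j$. It determines one linear coordinate $t_j$ of one of the coefficients $H_{j,X}$. Freeze all coordinates of $\omega$ other than $t_{j_1},\dots,t_J$.

For $i<j$, the bump $h_i$ vanishes on the domain of the level $j$ configuration. Suppose two points of $\Omega$ agree in $t_i$ for all $i>j$. Then, on that domain, their metrics differ exactly by $(t_j-t_j')\e_jh_j$. Approximating them by members of the cell, Lemma~\ref{bump} gives $|t_j-t_j'|\leq\tau$.

Thus $t_J$ is confined to an interval of length $\tau$. Given $t_J$, so is $t_{J-1}$, and so on. By Fubini's theorem, $\Omega$ has probability at most $(C\tau)^{J-j_1}$, where $C$ depends only on $\dim\mathcal P$.

Summing over chains, the $\omega$ appearing in a given cell of level $j_1$ have outer probability at most $(CN_1\tau)^{J-j_1}$. Choose $\tau<1/(CN_1)$, and then $\delta$ small and $j_1$ large. Letting $J\to\infty$ completes the proof.
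\end{proof}

\begin{proof}[Proof of Theorem A]
Take a countable atlas and compose its charts with all rational affine maps. We obtain countably many coordinate balls, each identified with $\B_1$. We also allow the metric to be multiplied by a positive rational constant. For each such choice, and integers $Q\geq2$ and $k\geq2$, let $\mathcal F$ be the set of $C^6$ metrics with $\|g-I\|_{C^2(\B_1)}\leq\delta_*$ that admit an area minimizing cycle $T$ in $\B_1$ such that:
\begin{itemize}
\item[(1)] $\|T\|(\B_1)\leq(Q+\frac14)\omega_n$;
\item[(2)] the set $\{\Theta\geq Q\}\cap\overline\B_{\delta_*}$ has no open cover of mesh less than $1/k$ and multiplicity at most $n-2$;
\item[(3)] $\|T\|(\B_{1/k}(X))\leq(Q-\frac12)\omega_nk^{-n}$ for some $X\in\spt T\cap\overline\B_{\delta_*}$.
\end{itemize}
Each $\mathcal F$ is closed under $C^6$ convergence on $\overline\B_1$. This follows from the compactness theorem for minimizers, the convergence of their supports, and upper semicontinuity of density.

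Suppose a smooth metric has a minimizer with $\dim\sing T\geq n-2$. Then it lies in some $\mathcal F$, for a small ball about the point $Y$ of Lemma~\ref{link}. Condition (1) holds because $\Theta(Y)=Q$. Condition (2) holds for large $k$, because by Alexander duality a closed subset of a ball of dimension at most $n-3$ cannot be linked by an $(m+1)$-cycle. Condition (3) holds for large $k$ by Lemma~\ref{mult}.

Conversely, let $g\in\mathcal F$. By (3) and monotonicity, $\Theta(X)<Q$ (we may assume $\delta_*$ small enough for this). So by Lemma~\ref{mult} the set in (2) is singular, and it has dimension at least $n-2$. By Theorem~\ref{structure}, $g$ has a germ in $\B_{1/2}$.

Suppose that the smooth metrics in some $\mathcal F$ contained a neighbourhood of a metric $g_0$. Then, for some $K\geq6$, $\mathcal F$ would contain all smooth $C^K$-small perturbations of $g_0$ supported in $\B_1$. Being closed, it would also contain the metrics given by Theorem~\ref{nogerm}. But these have no germs in $\B_{1/2}$. So each $\mathcal F$ is nowhere dense among smooth metrics, and the complement of their union is the required residual set.
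\end{proof}

The Corollary follows because a non-empty open subset of an $(n-2)$-manifold has dimension $n-2$, and a zero-dimensional set is totally disconnected.

\end{document}
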